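\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\obs}{\mathbf{obs}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Cut}{\mathsf{Cut}}
\newcommand{\Group}{\mathsf{Group}}
\newcommand{\Clear}{\mathsf{Clear}}
\newcommand{\pos}{\mathsf{pos}}
\setlist[enumerate]{label=(\roman*),itemsep=1pt}

\title{Directed feedback vertex set has finitely many obstructions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

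\begin{abstract}
\noindent Let $\cD_k$ be the class of digraphs that can be made acyclic by deleting at most $k$ vertices. This class is closed under butterfly minors. However, butterfly minors do not well-quasi-order even the acyclic digraphs, so no general principle guarantees that $\cD_k$ has finitely many minimal non-members. We prove that it does, and that each of these obstructions has at most $2^{\mathcal{O}(k\log^* k)}$ vertices. The bound is optimal up to the iterated logarithm: there are $2^{2^{\Omega(k)}}$ obstructions, and some have $2^{\Omega(k)}$ vertices. As a consequence, the optimal Erd\H{o}s--P\'osa function for directed cycles is computable.
\end{abstract}

\tableofcontents

\section{Introduction}

An arc $uv$ of a digraph is \emph{contractible} if it is the only arc leaving $u$ or the only arc entering $v$. A \emph{butterfly minor} of a digraph $D$ is a digraph obtained from $D$ by repeatedly deleting vertices, deleting arcs, and contracting contractible arcs\footnote{Our digraphs are finite and have no loops or parallel arcs. They may contain \emph{digons}, that is, directed cycles of length two. After a contraction, loops are discarded and parallel arcs are merged.}~\cite{JRST}. For a class $\cD$ closed under butterfly minors, an \emph{obstruction} is a digraph outside $\cD$ all of whose proper butterfly minors lie in $\cD$. We write $\obs(\cD)$ for the set of obstructions, taken up to isomorphism. A digraph lies in $\cD$ exactly when it has no butterfly minor in $\obs(\cD)$. The first question about such a characterization is whether it is finite.

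\subsection{Obstruction sets for digraphs}

For undirected graphs and ordinary minors, finiteness always holds, by the theorem of Robertson and Seymour~\cite{RS}. For butterfly minors there are infinite antichains. One example consists of the even undirected cycles, oriented so that every vertex is a source or a sink.

Infinite obstruction sets also occur for natural classes. Guenin and Thomas~\cite{GT} determined the obstructions for the digraphs in which every subdigraph has as many disjoint cycles as the size of its smallest feedback vertex set. Their list contains all odd bidirected cycles. The digraphs of directed treewidth one also have infinitely many obstructions~\cite{Wie}. Thus finiteness needs a separate argument for each class of digraphs.

\subsection{Feedback vertex sets}

A \emph{feedback vertex set} of a digraph $D$ is a set of vertices meeting all its directed cycles. We write $\tau(D)$ for the minimum size of such a set and $\nu(D)$ for the maximum number of vertex-disjoint directed cycles. We study the classes
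\[
\cD_k=\{D\mid \tau(D)\le k\},
\]
which are closed under butterfly minors.

The undirected counterpart is well understood. Its obstructions were determined for $k\le 2$ in~\cite{DCF}, and their order is polynomial in $k$~\cite{FLMS}. On digraphs in which every arc lies in a digon, $\tau$ is the vertex cover number. Critical graphs for that parameter have linear order, by a theorem of Erd\H{o}s and Gallai~\cite{EG}.

For general digraphs, Reed, Robertson, Seymour, and Thomas~\cite{RRST} proved Younger's conjecture that
\[
\mathsf{ep}(n)=\max\{\tau(D)\mid \nu(D)\le n\}
\]
is finite for every $n$. McCuaig~\cite{McC} showed that $\mathsf{ep}(1)=3$. On the algorithmic side, Chen, Liu, Lu, O'Sullivan, and Razgon~\cite{CLLOR} proved that membership in $\cD_k$ is fixed-parameter tractable. Lokshtanov, Ramanujan, and Saurabh~\cite{LRS} recently reduced the dependence on $k$ to $2^{\mathcal{O}(k\log^* k)}$. The problem has no polynomial kernel unless $\mathsf{NP}\subseteq\mathsf{coNP}/\mathsf{poly}$~\cite{KK,KLPRSZ}.

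Much less is known about $\obs(\cD_k)$. For $k=0$ it consists of the digon, and for $k=1$ its finiteness can be read off from~\cite{GT}. To our knowledge, it was not known whether $\obs(\cD_k)$ is finite for every $k$. Fixed-parameter tractability does not answer this question, since a class that is easy to recognize can have infinitely many obstructions.

\subsection{Our results}

We answer the question positively, with an explicit bound.

\begin{theorem}\label{thm:main}
There is a computable function $f_1:\N\to\N$ such that, for every $k\in\N$, every digraph in $\obs(\cD_k)$ has at most $f_1(k)$ vertices. In particular, $\obs(\cD_k)$ is finite. Moreover, $f_1(k)=2^{\mathcal{O}(k\log^* k)}$.
\end{theorem}

We derive Theorem~\ref{thm:main} from a statement about subdigraphs. Call a digraph $D$ \emph{critical} if it has no isolated vertex and $\tau(D-a)<\tau(D)$ for every arc $a$. A critical digraph stays critical when its arcs are subdivided, so its order cannot be bounded. The difference between its numbers of arcs and vertices can.

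\begin{theorem}\label{thm:critical}
There is a computable function $f_2:\N\to\N$ such that every critical digraph $D$ with $\tau(D)=h\ge1$ satisfies $|E(D)|-|V(D)|\le f_2(h)$. Moreover, $f_2(h)=2^{\mathcal{O}(h\log^* h)}$.
\end{theorem}

In contrast with the undirected case, exponential order is unavoidable.

\begin{theorem}\label{thm:lower}
For every $k\ge 18$, some digraph in $\obs(\cD_k)$ has more than $2^{\lfloor (k-4)/7\rfloor}$ vertices. Moreover, $|\obs(\cD_k)|=2^{2^{\Omega(k)}}$.
\end{theorem}

Theorem~\ref{thm:main} turns the determination of each value $\mathsf{ep}(n)$ into a finite problem.

\begin{corollary}\label{cor:ep}
The set $\obs(\cD_k)$ is computable from $k$, and the function $\mathsf{ep}$ is computable.
\end{corollary}

\subsection{Outline of the proof}

The upper bound is proved in two steps. Both concern \emph{demands}. A demand asks for a given number of disjoint paths from one vertex set to another, avoiding a few prescribed vertices.

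\paragraph{Certifying $\tau$ by demands.}
A branching algorithm for feedback vertex set proves that $\tau(D)>k$ by exhausting a search tree, and it computes a minimum separator at each node. We record the corresponding demand at every node. We then show that deleting a vertex cannot create a feedback vertex set of size $k$ unless it makes a recorded demand infeasible. After subdividing, it follows that every arc of a critical digraph is needed by one of boundedly many demands (Section~\ref{sec:demands}).

The search tree combines the usual branching on important separators~\cite{Marx,CLL} with the recursive pivoting of Lokshtanov, Ramanujan, and Saurabh~\cite{LRS}. The factor $\log^* k$ comes from their scheme. We need the individual steps of their algorithm, rather than its running time, so we prove a vertex version of it in Section~\ref{sec:run}.

\paragraph{From demands to order.}
Two arcs with the same head are needed by different demands, whose paths merge at that head. Outside a minimum feedback vertex set the digraph is acyclic. There, two systems of paths that merge too often can be rerouted so as to release a needed arc. This rerouting idea comes from network coding~\cite{LSB,Han}. It bounds the number of merges for each pair of demands, and Theorems~\ref{thm:critical} and~\ref{thm:main} follow (Section~\ref{sec:order}).

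\paragraph{Large obstructions.}
For Theorem~\ref{thm:lower} we use the selector gadget from the kernel lower bound of Kundu et al.~\cite{KLPRSZ}. We attach a binary code to its leaves in a way that survives the passage to an obstruction (Section~\ref{sec:lower}).

\section{Preliminaries}

We fix notation in Subsection~\ref{sub:basic} and relate critical digraphs to obstructions in Subsection~\ref{sub:critical}. Separators and demands are introduced in Subsections~\ref{sub:sep} and~\ref{sub:dem}.

\subsection{Basic definitions}\label{sub:basic}

\paragraph{Integers.}
We write $[n]=\{1,\dots,n\}$. Let $t_0=1$ and $t_{j+1}=2^{t_j}$. For $h\ge1$, let $\log^* h$ be the least $j$ with $t_j\ge h$.

\paragraph{Digraphs.}
Paths, walks, and cycles are directed, and a path may consist of one vertex. A \emph{linkage} is a set of pairwise vertex-disjoint paths. We write $E(D)$ for the arc set of $D$, $N^+_D(v)$ for the set of out-neighbors of $v$, and $d^-(v)$, $d^+(v)$ for the in-degree and out-degree of $v$. The result of contracting $uv$ is denoted by $D/uv$.

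\begin{observation}\label{obs:contract}
If $uv$ is contractible in $D$, then $\tau(D/uv)\le\tau(D)$ and $\nu(D/uv)\le\nu(D)$. If also $vu\notin E(D)$, then $\tau(D/uv)=\tau(D)$.
\end{observation}

\begin{proof}
Reversing all arcs if necessary, assume that $d^+(u)=1$. Then $D/uv$ is $D-u$ together with the arcs $wv$, for the in-neighbors $w\ne v$ of $u$. A cycle of $D/uv$ is a cycle of $D$, or becomes one when $u$ is inserted just before $v$. This proves the inequality for $\nu$. Every cycle through $u$ contains $v$, so $D$ has a minimum feedback vertex set avoiding $u$, and this set meets all cycles of $D/uv$. If $vu\notin E(D)$, then skipping $u$ turns every cycle of $D$ into a cycle of $D/uv$. In that case every feedback vertex set of $D/uv$ is one of $D$.
\end{proof}

\subsection{Critical digraphs and obstructions}\label{sub:critical}

Every arc of a critical digraph lies on a cycle, so all its in-degrees and out-degrees are positive.

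\begin{lemma}\label{lem:critcontract}
Let $uv$ be a contractible arc of a critical digraph $D$.
\begin{enumerate}
\item If $vu\in E(D)$, then $uv$ and $vu$ are the only arcs incident with $u$ or $v$.
\item Otherwise, the contraction merges no two arcs, and $D/uv$ is critical. The in-degree and out-degree of the new vertex are at least those of $u$ and those of $v$, and all other degrees are unchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $d^+(u)=1$.

(i) Every cycle meeting $\{u,v\}$ contains $v$, so $\tau(D)\le 1+\tau(D-\{u,v\})$. The right-hand side is the value of $\tau$ on the union of the digon and $D-\{u,v\}$. By criticality, this union is $D$.

(ii) Two arcs can merge only if $u$ and $v$ have a common in-neighbor $w$. Suppose they do, and take a minimum feedback vertex set $X$ of $D-wu$ that avoids $u$. By criticality, $D-X$ has a cycle, which must use $wu$ and $uv$. Replacing these two arcs by $wv$ gives a cycle of $(D-wu)-X$, a contradiction.

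So the new vertex has in-degree $d^-(u)+d^-(v)-1$ and out-degree $d^+(u)+d^+(v)-1$, and the claims on degrees follow. Each arc $a'$ of $D/uv$ comes from a unique arc $a$ of $D$, and $(D/uv)-a'=(D-a)/uv$. Observation~\ref{obs:contract} gives $\tau((D/uv)-a')\le\tau(D-a)<\tau(D)=\tau(D/uv)$.
\end{proof}

\begin{lemma}\label{lem:obs}
A digraph $D$ belongs to $\obs(\cD_k)$ if and only if $D$ is critical, $\tau(D)=k+1$, and every contractible arc of $D$ lies in a digon.
\end{lemma}

\begin{proof}
Deleting an arc lowers $\tau$ by at most one. Hence an obstruction is critical and has $\tau=k+1$. Its contractible arcs lie in digons by Observation~\ref{obs:contract}. Conversely, under the three conditions every deletion lowers $\tau$, and so does every contraction, by Lemma~\ref{lem:critcontract}(i).
\end{proof}

\subsection{Separators}\label{sub:sep}

Let $G$ be a digraph and let $A$ and $B$ be sets. Elements of $A$ and $B$ that are not vertices of $G$ are ignored. An \emph{$(A,B)$-path} is a path with first vertex in $A$ and last vertex in $B$. An \emph{$(A,B)$-separator} is a subset of $V(G)$ meeting all $(A,B)$-paths, and hence all walks from $A$ to $B$. It may intersect $A\cup B$. If $K$ is an $(A,B)$-separator, then so is every $(K,B)$-separator.

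A set $K\subseteq V(G)$ is \emph{$B$-closest} if it is the only $(K,B)$-separator of size at most $|K|$ (cf.~\cite{KW}). An $(A,B)$-separator is \emph{important} if it is inclusion-minimal and $B$-closest (cf.~\cite{Marx}). We need two standard facts.

\begin{lemma}\label{lem:sep}
Let $G$, $A$, and $B$ be as above.
\begin{enumerate}
\item Some minimum $(A,B)$-separator is $B$-closest.
\item Let $K$ be an $(A,B)$-separator. Let $B_0$ be the set of all $b\in B$ such that some path from $A$ to $b$ meets $K$ only in $b$. Then there is an important $(A,B)$-separator $K'$ with $B_0\subseteq K'$ and $|K'|\le|K|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Fix a maximum linkage of $(A,B)$-paths. By Menger's theorem, every minimum $(A,B)$-separator consists of one vertex from each path. Choose such a separator $Z$ maximizing the sum of the positions of its vertices along their paths. A $(Z,B)$-separator of size at most $|Z|$ is again a minimum $(A,B)$-separator, and it meets each path at or after the vertex of $Z$. Hence it equals $Z$.

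(ii) By (i), there is a $B$-closest minimum $(K,B)$-separator $Z$. Then $|Z|\le|K|$, and $Z$ contains a minimal $(A,B)$-separator $K'$. If $K''$ is a $(K',B)$-separator with $|K''|\le|K'|$, then $(Z\setminus K')\cup K''$ is a $(Z,B)$-separator of size at most $|Z|$. It therefore equals $Z$, and so $K''=K'$. Thus $K'$ is important.

Let $Q$ be a path from $A$ to $b\in B_0$ meeting $K$ only in $b$. Suppose that $Q$ contains some $z\in Z\setminus\{b\}$. By minimality of $Z$, some $(K,B)$-path meets $Z$ only in $z$. The part of this path after $z$ avoids $K$, since $Z$ is a $(K,B)$-separator. Following $Q$ up to $z$ and then this part gives a walk from $A$ to $B$ avoiding $K$, a contradiction. As $K'\subseteq Z$ must meet $Q$, we get $b\in K'$.
\end{proof}

\subsection{Demands and anchored pairs}\label{sub:dem}

\paragraph{Demands.}
A \emph{demand} is a tuple $\rho=(A,B,F,\lambda)$ consisting of three vertex sets and a non-negative integer. Its \emph{target} is $B$ and its \emph{order} is $|F|+\lambda$. A \emph{routing} of $\rho$ in a digraph $J$ is a linkage of $\lambda$ $(A,B)$-paths in $J-F$. The demand is \emph{feasible} in $J$ if it has a routing there. A vertex or arc $z$ of $J$ is \emph{essential} for $\rho$ if $\rho$ is feasible in $J$ but not in $J-z$.

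\paragraph{Anchored pairs.}
An \emph{anchored pair} $(J,W)$ consists of a digraph $J$ and a minimum feedback vertex set $W$ of $J$ such that each $w\in W$ has a designated out-neighbor $w^*$ of in-degree one and out-degree zero. For $U\subseteq W$ we write $U^*=\{w^*\mid w\in U\}$.

\section{Critical vertices are essential for few demands}\label{sec:demands}

This section is devoted to the following lemma.

\begin{lemma}\label{lem:demands}
There is a function $f_3:\N\to\N$ such that, for every anchored pair $(J,W)$ with $|W|=h\ge1$, there is a set $\cR$ of at most $f_3(h)$ demands with the following properties.
\begin{enumerate}
\item Every demand in $\cR$ is feasible in $J$, has order at most $3h$, and has its target in $W\cup W^*$.
\item Every vertex $e\in V(J)\setminus W$ with $\tau(J-e)<h$ is essential for some demand in $\cR$.
\end{enumerate}
Moreover, one may take $f_3(h)=2^{(14\log^* h+11)h+1}$.
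\end{lemma}

In Subsection~\ref{sub:robust} we show that few demands control the important separators of all vertex-deleted subdigraphs at once. In Subsection~\ref{sub:proc} we describe a procedure that assembles feedback vertex sets from such separators. We combine the two in Subsection~\ref{sub:collect}.

\subsection{Important separators after a deletion}\label{sub:robust}

The branching in the next proof is the standard one~\cite{CLL}. What we need is that the list it produces does not depend on the deleted vertex, and consists of separators of the whole digraph.

\begin{lemma}\label{lem:robust}
Let $G$ be a digraph, let $A$ and $B$ be sets, and let $a\in\N$. There are
\begin{itemize}
\item a set $\cZ(G,A,B,a)$ of at most $4^a$ $(A,B)$-separators of $G$, and
\item a set $\cR(G,A,B,a)$ of at most $2\cdot4^a$ demands, each feasible in $G$, of order at most $a+1$, and with target $B$,
\end{itemize}
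such that the following holds for every $e\in V(G)$. If all demands in $\cR(G,A,B,a)$ are feasible in $G-e$, then $\cZ(G,A,B,a)$ contains every important $(A,B)$-separator of $G-e$ of size at most $a$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the minimum size of an $(A,B)$-separator of $G$, and let $\mu=\max\{2a-\lambda,0\}$. By induction on $\mu$ we construct the two sets $\cZ$ and $\cR$, with $|\cZ|\le2^\mu$ and $|\cR|\le2^{\mu+1}-1$.

If $\lambda=0$, take $\cZ=\{\emptyset\}$ and $\cR=\emptyset$. If $\lambda>a$, take $\cZ=\emptyset$ and $\cR=\{(A,B,\emptyset,a+1)\}$. Assume now that $1\le\lambda\le a$, so that $\mu\ge1$. By Lemma~\ref{lem:sep}(i), $G$ has a $B$-closest minimum $(A,B)$-separator $Z$. Fix $v\in Z$. We form at most two smaller instances.

The first is $(G-v,A,B,a-1)$. Its minimum separators have size $\lambda-1$, so its measure is $\mu-1$. From the two sets given by induction we obtain $\cZ_1$ and $\cR_1$, by adding $v$ to every separator and to the third coordinate of every demand.

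The second instance is formed only if $v\notin B$. It is $(G,A',B,a)$, where $A'=(Z\setminus\{v\})\cup N^+_G(v)$. As $v\notin B$, every $(Z,B)$-path contains an $(A',B)$-path. Hence, in $G$ and in all its subdigraphs,
\begin{equation}\label{eq:chain}
\text{every $(A',B)$-separator is a $(Z,B)$-separator and an $(A,B)$-separator.}
\end{equation}
Since $Z$ is $B$-closest, the only candidate for an $(A',B)$-separator of $G$ of size at most $\lambda$ is $Z$. But in a maximum linkage of $(A,B)$-paths, the part after $v$ of the path through $v$ is an $(A',B)$-path avoiding $Z$. So the minimum separators of the second instance have size more than $\lambda$, and its measure is at most $\mu-1$. Let $\cZ_2$ and $\cR_2$ be the sets given by induction. If $v\in B$, let both be empty. Put
\[
\cZ=\cZ_1\cup\cZ_2\qquad\text{and}\qquad \cR=\cR_1\cup\cR_2\cup\{(A,B,\emptyset,\lambda)\}.
\]
The size bounds and the two listed properties follow from induction and~\eqref{eq:chain}.

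Suppose that all demands in $\cR$ are feasible in $G'=G-e$. Let $K$ be an important $(A,B)$-separator of $G'$ with $|K|\le a$. The digraph $G'$ has disjoint $(A,B)$-paths $P_1,\dots,P_\lambda$. Each $P_i$ contains exactly one vertex $z_i$ of $Z$, and in particular $e\notin Z$.

\medskip
\noindent\emph{Claim: $K$ is a $(Z,B)$-separator of $G'$.}

\smallskip
\noindent\emph{Proof of the claim:} Let $K_0$ be the set of vertices of $K$ reachable from $A$ in $G'-Z$. Let $I$ be the set of indices $i$ such that $K$ meets $P_i$ strictly before $z_i$. Each such path contains a vertex of $K_0$, so
\[
K'=(K\setminus K_0)\cup\{z_i\mid i\in I\}
\]
has size at most $|K|$. We show that $K'$ is a $(K\cup Z,B)$-separator of $G'$. Since $K$ is $B$-closest, this implies $K'=K$ and proves the claim.

Suppose that a $(K\cup Z,B)$-path $Q$ of $G'$ avoids $K'$. It starts in $K_0\cup Z$. No vertex of $K_0$ reaches $B$ in $G'-Z$, so $Q$ meets $Z$. Let $z_i$ be its last vertex in $Z$. For the same reason, the part of $Q$ from $z_i$ onwards avoids $K_0$, and therefore it avoids $K$. As $z_i\notin K'$, we have $i\notin I$. Following $P_i$ up to $z_i$ and then $Q$ gives a walk from $A$ to $B$ in $G'-K$, a contradiction.\hfill$\diamond$
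\medskip

If $v\in K$, then $K\setminus\{v\}$ is a minimal $(A,B)$-separator of $G'-v$. It is also $B$-closest there, because adding $v$ to a $(K\setminus\{v\},B)$-separator of $G'-v$ gives a $(K,B)$-separator of $G'$. By induction, $K\in\cZ_1$.

If $v\notin K$, then the claim shows that $v\notin B$ and that $K$ is an $(A',B)$-separator of $G'$. By~\eqref{eq:chain} it is a minimal one, and it is $B$-closest. By induction, $K\in\cZ_2$.
\end{proof}

\subsection{A procedure for finding feedback vertex sets}\label{sub:proc}

Let $(J,W)$ be an anchored pair with $|W|=h\ge1$, and fix a linear order on $W$. The following nondeterministic procedure is a vertex version of the algorithm in~\cite{LRS}. It maintains a set $F\subseteq V(J)$ of deleted vertices and a set $U\subseteq W$ of unprocessed vertices. Every choice has a \emph{price}. Every choice of a set $K$ also has a \emph{query} $(F,A,B)$, which indicates that $K$ is meant to separate $A$ from $B$ once $F$ is deleted.

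\begin{description}
\item[$\Cut(x)$:] Choose $K\subseteq V(J)\setminus F$, with query $(F,N_J^+(x),U)$ and price $3|K|+1$. Add $K$ to $F$ and remove $x$ from $U$.

\item[$\Group(x)$:] Choose $K\subseteq V(J)\setminus F$, with query $(F,\{x\},U^*)$ and price $3|K|+1$. Then choose $Y\subseteq U$ with $Y^*\subseteq K$, at price $|K|$, and return $Y$. The sets $F$ and $U$ do not change.

\item[$\Clear(C,0)$:] Call $\Cut(x)$ for each $x\in C$, in the fixed order.

\item[$\Clear(C,j)$, for $j\ge1$:] Choose a set $\Pi\subseteq C$ of \emph{pivots}, at price $|C|$. For each pivot choose a label in $[t_j]$, at price $t_{j-1}$. Go through the pivots by increasing label, breaking ties by the fixed order. For each pivot $x$, set $Y=\Group(x)$, call $\Clear(Y\setminus\{x\},j-1)$, and call $\Cut(x)$. Finally, call $\Clear(C\cap U,j-1)$.
\end{description}

The procedure starts by choosing $F\subseteq W$, at price $h$. It sets $U=W\setminus F$ and calls $\Clear(U,\log^* h)$. A \emph{run} is the sequence of choices made in an execution, or an initial part of such a sequence. It is \emph{complete} if it covers the whole execution. Its price is the sum of the prices of its choices. We set
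\[
L=(14\log^* h+7)h .
\]

\begin{lemma}\label{lem:run}
Let $e\in V(J)\setminus W$ satisfy $\tau(J-e)<h$. There is a complete run of price at most $L$ in which
\begin{enumerate}
\item $|F|<h$ and $e\notin F$ hold throughout,
\item every set chosen for a query $(F,A,B)$ is an important $(A,B)$-separator of $J-F-e$ of size less than $2h$, and
\item $\Cut(x)$ is called exactly once for each $x$ in the initial set $U$.
\end{enumerate}
\end{lemma}

We prove Lemma~\ref{lem:run} in Section~\ref{sec:run}.

\subsection{Collecting the demands}\label{sub:collect}

\begin{proof}[Proof of Lemma~\ref{lem:demands}]
Fix the sets given by Lemma~\ref{lem:robust} for all arguments. Call a run \emph{listed} if every set $K$ that it chooses for a query $(F,A,B)$ belongs to $\cZ(J-F,A,B,|K|)$.

Given the earlier choices of a listed run, a choice of price $p$ can be encoded by $p$ bits in a prefix-free way. For a set $K$, use $|K|+1$ bits to give its size in unary and $2|K|$ bits for its index in the list. Every other choice has a price $p$ that is known in advance and at most $2^p$ options. A query posed directly after a listed run is determined by the encoding of that run. Hence fewer than $2^{L+1}$ queries can be posed directly after listed runs of price at most $L$.

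For every such query $(F,A,B)$ with $|F|<h$, and every $a<2h$, take the demands in $\cR(J-F,A,B,a)$ and add $F$ to their third coordinate. Let $\cR$ consist of all resulting demands. They satisfy (i), and
\[
|\cR|\le2^{L+1}\sum_{a<2h}2\cdot4^a\le2^{L+1+4h}=f_3(h).
\]

Let $e\in V(J)\setminus W$ satisfy $\tau(J-e)<h$. Suppose that all demands in $\cR$ are feasible in $J-e$, and consider the run given by Lemma~\ref{lem:run}. We show by induction on its length that it is listed. Assume that it is listed up to the moment when it chooses $K$ for a query $(F,A,B)$. By the definition of $\cR$, all demands in $\cR(J-F,A,B,|K|)$ are feasible in $J-F-e$. Since $K$ is important in $J-F-e$, Lemma~\ref{lem:robust} gives $K\in\cZ(J-F,A,B,|K|)$, as required.

It follows that every chosen set $K$ is a separator of $J-F$, and not only of $J-F-e$. When $\Cut(x)$ is called we have $x\in U$, so the chosen set meets every cycle of $J-F$ through $x$. Every vertex of $W$ is either in the initial set $F$ or the argument of a call of $\Cut$. Therefore the final set $F$ meets every cycle of $J$. Its size is less than $h=\tau(J)$, a contradiction. This proves (ii).
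\end{proof}

\section{From few demands to small order}\label{sec:order}

We now prove Theorems~\ref{thm:main} and~\ref{thm:critical}. Subsection~\ref{sub:junction} treats two demands, and Subsection~\ref{sub:bound} sums over all pairs.

\subsection{Junctions of two demands}\label{sub:junction}

Let $\rho$ and $\sigma$ be demands that are feasible in $J$. A vertex $v$ is a \emph{junction} of $\rho$ and $\sigma$ if it is the head of two distinct arcs $a_v$ and $b_v$, where $a_v$ is essential for $\rho$ and $b_v$ is essential for $\sigma$. A routing uses at most one arc entering $v$, so $a_v$ and $b_v$ are unique. The next lemma adapts the rerouting arguments of~\cite{LSB,Han} to digraphs with cycles and to demands with forbidden vertices.

\begin{lemma}\label{lem:junction}
Let $J$ be a digraph with a feedback vertex set $W$ of size $h$. Two demands of order at most $q$ that are feasible in $J$ have at most $h+2q(q+h)^2$ junctions.
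\end{lemma}

\begin{proof}
Let the demands be $\rho=(A_\rho,B_\rho,F_\rho,\lambda_\rho)$ and $\sigma=(A_\sigma,B_\sigma,F_\sigma,\lambda_\sigma)$, with routings $\mathcal P$ and $\mathcal Q$. Form $\widehat J$ by replacing each vertex $u$ by a \emph{vertex arc} $u^-u^+$, and each arc $uv$ by $u^+v^-$. We identify $uv$ with $u^+v^-$. A path of $J$ from $s$ to $t$ becomes a path of $\widehat J$ from $s^-$ to $t^+$. Let $P$ and $Q$ be the arc sets corresponding in this way to $\mathcal P$ and $\mathcal Q$. The \emph{imbalance} of an arc set at a vertex is its out-degree there minus its in-degree.

Let $R_P$ consist of the reverses of the arcs of $P$, together with the arcs of $Q\setminus P$ other than the vertex arcs of $F_\rho$. Define $R_Q$ symmetrically. We first observe that
\begin{equation}\label{eq:residual}
\text{the reverse of an arc essential for $\rho$ lies on no closed walk of $R_P$.}
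\end{equation}
Indeed, if the reverse of such an arc $a$ lies on a closed walk, then it lies on a cycle. Remove from $P$ the arcs whose reverses are on this cycle, and add the other arcs of the cycle. The new set has the same imbalances as $P$, and contains neither $a$ nor a vertex arc of $F_\rho$. It therefore contains $\lambda_\rho$ arc-disjoint paths from the first vertices of the paths forming $P$ to their last vertices. Such a path uses $u^-u^+$ whenever it visits $u^-$ or $u^+$. So these paths give a routing of $\rho$ in $J-a$, a contradiction. The analogue of~\eqref{eq:residual} holds for $\sigma$ and $R_Q$.

Let $\Delta$ consist of the arcs of $Q\setminus P$ and the reverses of the arcs of $P\setminus Q$, omitting those that come from vertex arcs of $F_\rho\cup F_\sigma$. Then $\Delta$ is contained in $R_P$, and the reverse of $\Delta$ is contained in $R_Q$. Before the omission, the positive imbalances sum to at most $\lambda_\rho+\lambda_\sigma$. Each omitted arc raises this sum by at most one. Hence $\Delta$ has an arc-disjoint decomposition into cycles and at most $2q$ paths, where the ends of the paths have non-zero imbalance.

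Let $v$ be a junction. Then $a_v\in P\setminus Q$, $b_v\in Q\setminus P$, and $v^-v^+\in P\cap Q$. So, in $\Delta$, the only arc entering $v^-$ is $b_v$, and the only arc leaving $v^-$ is the reverse of $a_v$. One member of the decomposition uses both arcs. By~\eqref{eq:residual} this member is a path, which we call $M_v$.

Deleting $W$ breaks each of $\mathcal P$ and $\mathcal Q$ into at most $q+h$ paths, called \emph{segments}. Label each junction $v\notin W$ by $M_v$ and by the segments of $\mathcal P$ and $\mathcal Q$ containing $v$. There are at most $2q(q+h)^2$ labels, so it suffices to show that no label is repeated.

Suppose that distinct junctions $v$ and $w$ have the same label. As $J-W$ is acyclic, they appear in the same order on both segments, say with $v$ first. If $M_v$ visits $v^-$ before $w^-$, follow it from $v^-$ to $w^-$ and return backwards along $P$. This is a closed walk of $R_P$ containing the reverse of $a_v$. If $M_v$ visits $w^-$ first, follow its reverse from $v^-$ to $w^-$ and return backwards along $Q$. This is a closed walk of $R_Q$ containing the reverse of $b_v$. The first case contradicts~\eqref{eq:residual}, and the second contradicts its analogue for $\sigma$.
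\end{proof}

\subsection{Bounding the order of an obstruction}\label{sub:bound}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
We set $f_2(h)=49h^3f_3(h)^2$. Let $W$ be a minimum feedback vertex set of $D$. Form $J$ by subdividing every arc $a$ of $D$ with a new vertex $e_a$, and then adding a new vertex $w^*$ and the arc $ww^*$ for each $w\in W$. In a feedback vertex set of $J$, a vertex $e_a$ can be replaced by the head of $a$. Thus $\tau(J)=h$, and $(J,W)$ is an anchored pair. Let $\cR$ be given by Lemma~\ref{lem:demands}.

Let $a$ be an arc of $D$ with head $v$. Since $\tau(J-e_a)\le\tau(D-a)<h$, the vertex $e_a$ is essential for some $\rho_a\in\cR$. It does not belong to the target of $\rho_a$, and its only out-neighbor is $v$. So every routing of $\rho_a$ uses the arc $e_av$, which is therefore essential for $\rho_a$.

If $a$ and $b$ are distinct arcs of $D$ with the same head $v$, then $\rho_a\ne\rho_b$, and $v$ is a junction of these two demands. The pair $\{a,b\}$ is determined by $v$ and $\{\rho_a,\rho_b\}$. By Lemma~\ref{lem:junction} with $q=3h$,
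\[
|E(D)|-|V(D)|=\sum_{v\in V(D)}\bigl(d^-(v)-1\bigr)\le\sum_{v\in V(D)}\binom{d^-(v)}{2}\le\binom{|\cR|}{2}(h+96h^3)\le f_2(h).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We set $f_1(k)=f_2(k+1)+2(k+1)$. Let $D\in\obs(\cD_k)$. By Lemma~\ref{lem:obs}, $D$ is critical and $\tau(D)=k+1$. The arc entering a vertex of in-degree one is contractible. By Lemmas~\ref{lem:obs} and~\ref{lem:critcontract}(i), such a vertex lies in a digon that forms a component of $D$. Hence there are at most $2(k+1)$ such vertices. Each other vertex contributes at least one to $\sum_v(d^-(v)-1)$, and this sum is at most $f_2(k+1)$ by Theorem~\ref{thm:critical}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ep}]
To compute $\obs(\cD_k)$, test all digraphs with at most $f_1(k)$ vertices. Since $\nu$ does not increase under butterfly minors, $\mathsf{ep}(n)>k$ holds if and only if some $D\in\obs(\cD_k)$ has $\nu(D)\le n$. Check this condition for $k=0,1,2,\dots$. By~\cite{RRST} it eventually fails, and the first $k$ for which it fails is $\mathsf{ep}(n)$.
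\end{proof}

\section{Proof of Lemma~\ref{lem:run}}\label{sec:run}

The argument follows the plan of~\cite{LRS}. In Subsection~\ref{sub:extremal} we fix one extremal solution. In Subsection~\ref{sub:steps} we use it to guide $\Cut$ and $\Group$, and in Subsection~\ref{sub:pivots} we choose the pivots.

\subsection{An extremal solution}\label{sub:extremal}

Let $G=J-e$. Number the vertices of $J$ by listing $J-W$ in topological order, followed by $W$, and write $\pos(v)$ for the number of $v$. Thus $\pos(u)<\pos(v)$ for every arc $uv$ with $u\notin W$. Among the minimum feedback vertex sets of $G$, choose $X$ maximizing $\sum_{v\in X}\pos(v)$. Then $|X|<h$. The vertices of $W^*$ lie on no cycle, so none of them belongs to $X\cup\{e\}$.

For $x\in W\setminus X$, let $R(x)$ be the set of vertices reachable from $x$ in the acyclic digraph $G-X$, including $x$. Let $\partial(x)$ be the set of vertices of $X$ with an in-neighbor in $R(x)$. We write $Y(x)=R(x)\cap U$, always for the current value of $U$.

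For a state $(F,U)$ of the procedure, put $P=W\setminus(X\cup U)$. The state is \emph{sound} if
\begin{itemize}
\item $X\cap W\subseteq F\subseteq X$ and $U\subseteq W\setminus X$, and
\item in $G-F$, no cycle meets $P$ and no path leads from $P$ to $U$.
\end{itemize}
In a sound state every cycle of $G-F$ meets $U$, because it meets $W$.

\begin{lemma}\label{lem:sound}
Let $(F,U)$ be sound.
\begin{enumerate}
\item Every set $K\subseteq X\setminus F$ is $U$-closest in $G-F$.
\item Every $x\in P$ satisfies $\partial(x)\subseteq F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $K'$ be a $(K,U)$-separator of $G-F$. A cycle of $G$ avoiding $X\setminus K$ lies in $G-F$ and meets both $K$ and $U$. Hence it meets $K'$. So $X'=(X\setminus K)\cup K'$ is a feedback vertex set of $G$. It follows that $|K'|\ge|K|$. If equality holds, then $K'$ is disjoint from $X\setminus K$ and $X'$ is minimum.

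By Menger's theorem, $G-F$ has $|K|$ disjoint $(K,U)$-paths. We may assume that each meets $U$ only in its last vertex. By soundness they avoid $P$ and $X\cap W$, so $\pos$ increases along each of them. If $|K'|=|K|$, then $K'$ consists of one vertex from each path, while $K$ consists of their first vertices. The choice of $X$ now forces $K'=K$.

(ii) Suppose that $y\in\partial(x)\setminus F$. Then $x$ reaches $y$ in $G-F$. By minimality of $X$, some cycle of $G$ meets $X$ only in $y$. This cycle lies in $G-F$, so it meets $U$. Thus $x$ reaches $U$ in $G-F$, contrary to soundness.
\end{proof}

\subsection{The two basic steps}\label{sub:steps}

Call the choice of a set $K$ for a query $(F,A,B)$ \emph{good} if $K$ is an important $(A,B)$-separator of $G-F$ and $|K|<2h$.

\begin{lemma}\label{lem:steps}
Let $(F,U)$ be sound and let $x\in U$.
\begin{enumerate}
\item If $Y(x)=\{x\}$, then $\Cut(x)$ has a good choice that leads to a sound state.
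\item $\Group(x)$ can make a good choice and return $Y(x)$, at total price at most $5(|Y(x)|+|\partial(x)\setminus F|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) An $(N_J^+(x),U)$-path in $G-X$ would end in $Y(x)=\{x\}$, and would therefore give a cycle in $G-X$. So $X\setminus F$ is an $(N_J^+(x),U)$-separator of $G-F$. Choose a minimal such separator $K\subseteq X\setminus F$. It is important by Lemma~\ref{lem:sound}(i), and $|K|<h$. In $G-F-K$ there is no cycle through $x$ and no path from $x$ to $U\setminus\{x\}$. Hence the new state is sound.

(ii) Let $K_0=(\partial(x)\setminus F)\cup Y(x)^*$. Consider a path from $x$ to $U^*$ in $G-F$. If it avoids $X$, then it ends in $Y(x)^*$. Otherwise its first vertex in $X$ belongs to $\partial(x)\setminus F$. So $K_0$ is an $(\{x\},U^*)$-separator of $G-F$. For each $u\in Y(x)$ there is a path from $x$ to $u^*$ in $G-X$, and it meets $K_0$ only in $u^*$. By Lemma~\ref{lem:sep}(ii), there is an important $(\{x\},U^*)$-separator $K$ of $G-F$ with $Y(x)^*\subseteq K$ and $|K|\le|K_0|<2h$. Choosing $K$ and then $Y(x)$ has price $4|K|+1\le5|K_0|$.
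\end{proof}

\subsection{Choosing the pivots}\label{sub:pivots}

A set $C\subseteq U$ is \emph{$j$-closed} if every $x\in C$ satisfies $Y(x)\subseteq C$ and $|Y(x)|\le t_j$.

\begin{lemma}\label{lem:clear}
Let $(F,U)$ be sound and let $C\subseteq U$ be $j$-closed. Then $\Clear(C,j)$ can be executed so that all states are sound, all choices of sets $K$ are good, and $\Cut$ is called once for each vertex of $C$ and for no other vertex. Moreover, if $g$ vertices are added to $F$, then the price of this execution is at most $(7j+3)(|C|+g)$.
\end{lemma}

\begin{proof}
We use induction on $j$. If $j=0$, then $Y(x)=\{x\}$ for all $x\in C$. Lemma~\ref{lem:steps}(i) applies to every call, and the price is $3g+|C|$.

Let $j\ge1$. For $x\in C$, let $\ell(x)\in[t_j]$ be the value of $|Y(x)|$ at the start of the call. Since $G-X$ is acyclic,
\begin{equation}\label{eq:labels}
\ell(u)<\ell(x)\qquad\text{for all distinct $u,x\in C$ with $u\in R(x)$.}
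\end{equation}
To define the pivots, start with $U'=U$ and scan $C$ by increasing $\ell$, breaking ties by the fixed order. If the scanned vertex $x$ satisfies $|R(x)\cap U'|>t_{j-1}$, declare it a pivot with label $\ell(x)$, put $Y_x=R(x)\cap U'$, and remove $Y_x$ from $U'$. By~\eqref{eq:labels}, no vertex is removed before it is scanned, so $x\in Y_x$. The sets $Y_x$ are disjoint subsets of $C$, each of size more than $t_{j-1}$. Hence choosing these pivots and labels has price at most $2|C|$.

The procedure treats the pivots in the order of the scan. We maintain that, when it reaches a pivot $x$, the set $U$ equals the value that $U'$ had when $x$ was scanned. Then $Y(x)=Y_x$, and we let $\Group(x)$ return this set, using Lemma~\ref{lem:steps}(ii).

Let $u\in Y_x\setminus\{x\}$. By acyclicity, $Y(u)\subseteq Y_x\setminus\{x\}$. By~\eqref{eq:labels}, $u$ was scanned before $x$. It was not removed, so it is not a pivot, and therefore $|Y(u)|\le t_{j-1}$. Thus $Y_x\setminus\{x\}$ is $(j-1)$-closed, and induction applies to it. Afterwards $Y(x)=\{x\}$, so Lemma~\ref{lem:steps}(i) applies to $\Cut(x)$. Exactly $Y_x$ has now been removed from $U$, as required. After the last pivot, $C\cap U$ contains no pivot. So it is $(j-1)$-closed, and induction applies to the final call.

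It remains to bound the price. Once $\Cut(x)$ has finished, Lemma~\ref{lem:sound}(ii) gives $\partial(x)\subseteq F$. So the vertices of $\partial(x)\setminus F$ that are counted in the price of $\Group(x)$ are added to $F$ while the pivot $x$ is being treated. Consequently, the calls of $\Group$ made directly by $\Clear(C,j)$ have total price at most $5(|C|+g)$. The recursive calls and the direct calls of $\Cut$ partition both $C$ and the $g$ added vertices. Their total price is at most $(7(j-1)+3)(|C|+g)$. Adding $2|C|$ for the pivots and their labels gives the claimed bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:run}]
Choose $F=X\cap W$ at the start. The resulting state is sound, and $U=W\setminus X$ is $(\log^* h)$-closed. Execute $\Clear(U,\log^* h)$ as in Lemma~\ref{lem:clear}. Properties (ii) and (iii) follow from that lemma, and (i) holds because $F\subseteq X$ throughout. The total price is at most $h+(7\log^* h+3)\cdot2h=L$.
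\end{proof}

\section{Many large obstructions}\label{sec:lower}

In this section we prove Theorem~\ref{thm:lower}. We use the following gadget of Kundu, Lokshtanov, Panolan, Ramanujan, Saurabh, and Zehavi~\cite[Lemma~3.1]{KLPRSZ}.

\begin{proposition}\label{prop:selector}
For every $d\in\N$ there is a digraph $S_d$, with a \emph{root} $r$ of in-degree zero and $2^d$ \emph{leaves} of out-degree zero, such that
\begin{enumerate}
\item $S_d$ has $5d$ vertex-disjoint cycles,
\item if $X$ is a feedback vertex set of $S_d$ with $|X|\le5d$, then $r\notin X$ and some leaf is reachable from $r$ in $S_d-X$, and
\item for every leaf $w$ there is a feedback vertex set $X_w$ of size $5d$ such that $w$ is the only leaf reachable from $r$ in $S_d-X_w$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $d=\lfloor(k-4)/7\rfloor\ge2$, let $m$ be the odd number in $\{d+2,d+3\}$, and put $k_0=5d+2m-2\le k$. By Lemma~\ref{lem:obs}, adding $k-k_0$ disjoint digons maps $\obs(\cD_{k_0})$ injectively into $\obs(\cD_k)$. So it suffices to construct obstructions for $\cD_{k_0}$.

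A \emph{code} is a set of $2^d$ vectors of even weight in $\{0,1\}^m$ that contains $00\cdots0$, $01\cdots1$, and $1\cdots10$. In a code, every coordinate takes both values. Since $m$ is odd, any two vectors of a code agree in some coordinate. The number of codes is
\[
\binom{2^{m-1}-3}{2^d-3}\ge2^{2^d-3}.
\]

Given a code $\cC$, name the leaves of $S_d$ as $w_c$, for $c\in\cC$. Build a digraph $D$ by adding a vertex set $Q=Q_1\cup\dots\cup Q_m$, where $Q_i=\{q_i^0,q_i^1\}$, and the following arcs:
\begin{itemize}
\item both arcs between any two vertices of $Q$ in different parts $Q_i$,
\item the arc $qr$ for every $q\in Q$, and
\item the arc $w_cq_i^{c_i}$ for every $c\in\cC$ and $i\in[m]$.
\end{itemize}

Suppose that $D$ has a feedback vertex set $X$ of size at most $k_0$. It has at least $5d$ vertices in $S_d$ and contains all but at most one part of $Q$. Hence it has exactly $5d$ vertices in $S_d$ and is disjoint from some $Q_i$. By Proposition~\ref{prop:selector}(ii), there is a path from $r$ to some $w_c$ in $S_d-X$. This path closes into a cycle through $q_i^{c_i}$, a contradiction.

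On the other hand, for $c\in\cC$ and $i\in[m]$, the set $X_{w_c}\cup(Q\setminus Q_i)$ has size $k_0$. Every cycle avoiding it uses both $w_cq_i^{c_i}$ and $q_i^{c_i}r$. Therefore $\tau(D)=k_0+1$, and deleting any arc with exactly one end in $Q$ lowers $\tau$.

Let $D_0$ be a minimal subdigraph of $D$ with $\tau(D_0)=k_0+1$. It is critical and contains all arcs with exactly one end in $Q$. A feedback vertex set of $D_0[Q]$, together with $r$ and any set $X_w$, meets all cycles of $D_0$. Hence $\tau(D_0[Q])\ge2m-2$. It follows that every $q\in Q$ lies on a cycle of $D_0[Q]$. Otherwise, $q$ and a part not containing $q$ would induce an acyclic digraph on three vertices.

Thus, in $D_0$, every vertex of $Q$ has in-degree and out-degree at least two. Moreover, every leaf has out-degree $m$ and $r$ has in-degree $2m$. So every arc incident with $Q$ has a tail of out-degree at least two and a head of in-degree at least two.

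Now contract, for as long as possible, contractible arcs that lie in no digon. By Observation~\ref{obs:contract} and Lemmas~\ref{lem:critcontract} and~\ref{lem:obs}, the result is an obstruction $O_\cC\in\obs(\cD_{k_0})$. During this process degrees do not decrease and arcs do not merge. So no arc incident with $Q$ is contracted. No two leaves are identified, because they have a common out-neighbor in $Q$. In particular, $O_\cC$ has more than $2^d$ vertices.

The non-empty sets $N^+_{O_\cC}(v)\cap Q$ with $v\notin Q$ are exactly the sets $\{q_i^{c_i}\mid i\in[m]\}$ with $c\in\cC$. Hence $\cC$ is determined by $O_\cC$ together with the positions of the $2m$ vertices $q_i^b$. By Theorem~\ref{thm:main}, each isomorphism type arises from at most $f_1(k_0)^{2m}=2^{\mathcal{O}(k^2\log^* k)}$ codes. We conclude that
\[
|\obs(\cD_k)|\ge2^{\,2^d-3-\mathcal{O}(k^2\log^* k)}=2^{2^{\Omega(k)}}.\qedhere
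\]
\end{proof}

\section{Concluding remarks}

We have shown that $\obs(\cD_k)$ is finite, and that the largest order of its members lies between $2^{\Omega(k)}$ and $2^{\mathcal{O}(k\log^* k)}$. We do not close this gap. The iterated logarithm enters only through the price $L$ in Lemma~\ref{lem:run}. A procedure of the same kind with runs of linear price would give the bound $2^{\Theta(k)}$.

It is natural to ask what happens when the acyclic digraphs are replaced by another target class, such as the digraphs with no cycle longer than a fixed length. Are there finitely many obstructions to being within $k$ vertex deletions of that class? Our proof does not extend directly, because Lemma~\ref{lem:junction} relies on two paths outside $W$ meeting their common vertices in the same order.

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{99}

\bibitem{CLL} J.~Chen, Y.~Liu, and S.~Lu. An improved parameterized algorithm for the minimum node multiway cut problem. \emph{Algorithmica}, 55:1--13, 2009.

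\bibitem{CLLOR} J.~Chen, Y.~Liu, S.~Lu, B.~O'Sullivan, and I.~Razgon. A fixed-parameter algorithm for the directed feedback vertex set problem. \emph{Journal of the ACM}, 55(5), Article~21, 2008.

\bibitem{DCF} M.~J. Dinneen, K.~Cattell, and M.~R. Fellows. Forbidden minors to graphs with small feedback sets. \emph{Discrete Mathematics}, 230:215--252, 2001.

\bibitem{EG} P.~Erd\H{o}s and T.~Gallai. On the minimal number of vertices representing the edges of a graph. \emph{Publications of the Mathematical Institute of the Hungarian Academy of Sciences}, 6:181--203, 1961.

\bibitem{FLMS} F.~V. Fomin, D.~Lokshtanov, N.~Misra, and S.~Saurabh. Planar $\mathcal F$-deletion: approximation, kernelization and optimal FPT algorithms. In \emph{Proceedings of FOCS}, pages 470--479, 2012.

\bibitem{GT} B.~Guenin and R.~Thomas. Packing directed circuits exactly. \emph{Combinatorica}, 31:397--421, 2011.

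\bibitem{Han} G.~Han. Menger's paths with minimum mergings. arXiv:0805.4059, 2008.

\bibitem{JRST} T.~Johnson, N.~Robertson, P.~D. Seymour, and R.~Thomas. Directed tree-width. \emph{Journal of Combinatorial Theory, Series B}, 82:138--154, 2001.

\bibitem{KK} T.~Koana and S.~Kumabe. A polynomial compression lower bound for Directed Feedback Vertex Set. arXiv:2612.13108, 2026.

\bibitem{KW} S.~Kratsch and M.~Wahlstr\"om. Representative sets and irrelevant vertices: new tools for kernelization. \emph{Journal of the ACM}, 67(3), Article~16, 2020.

\bibitem{KLPRSZ} M.~Kundu, D.~Lokshtanov, F.~Panolan, M.~S. Ramanujan, S.~Saurabh, and M.~Zehavi. Directed Feedback Vertex Set has no polynomial kernel. arXiv:2612.15451, 2026.

\bibitem{LSB} M.~Langberg, A.~Sprintson, and J.~Bruck. The encoding complexity of network coding. \emph{IEEE Transactions on Information Theory}, 52(6):2386--2397, 2006.

\bibitem{LRS} D.~Lokshtanov, M.~S. Ramanujan, and S.~Saurabh. When recursion is better than permutation: breaking the factorial barrier for Directed Feedback Vertex Set. arXiv:2612.23251, 2026.

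\bibitem{Marx} D.~Marx. Parameterized graph separation problems. \emph{Theoretical Computer Science}, 351:394--406, 2006.

\bibitem{McC} W.~McCuaig. Intercyclic digraphs. In \emph{Graph Structure Theory}, Contemporary Mathematics 147, pages 203--245. American Mathematical Society, 1993.

\bibitem{RRST} B.~Reed, N.~Robertson, P.~D. Seymour, and R.~Thomas. Packing directed circuits. \emph{Combinatorica}, 16:535--554, 1996.

\bibitem{RS} N.~Robertson and P.~D. Seymour. Graph minors. XX. Wagner's conjecture. \emph{Journal of Combinatorial Theory, Series B}, 92:325--357, 2004.

\bibitem{Wie} S.~Wiederrecht. A note on directed treewidth. arXiv:1910.01826, 2019.

\end{thebibliography}

\end{document}
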